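\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem \ref{thm:slope}}
\newtheorem*{thmB}{Theorem \ref{thm:fine}}
\newtheorem*{thmC}{Theorem \ref{thm:failure}}
\newtheorem*{corD}{Corollary \ref{cor:quintic}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\LL}{\mathbf L}
\newcommand{\DD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
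\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\lExt}{\mathcal Ext}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}

\title{Rationality of Donaldson--Thomas series in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the higher rank rationality problem for Donaldson--Thomas invariants of a projective Calabi--Yau threefold, with no coprimality assumption on rank and degree.
For slope stability, the generating series in the third Chern character is a power of the MacMahon function times a rational function, and this function has a $q\leftrightarrow q^{-1}$ symmetry.
The series counting PT-semistable complexes are rational as well.
For Gieseker stability, rationality holds in all classes of positive rank if and only if the threefold has Euler characteristic zero.
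\end{abstract}

\maketitle

\section{Introduction}
The Donaldson--Thomas (DT) invariants of a smooth projective Calabi--Yau threefold $X$ are virtual counts of stable sheaves \cite{Th}.
Joyce and Song \cite{JS} extended them to classes that contain strictly semistable sheaves.

In rank one, Maulik, Nekrasov, Okounkov and Pandharipande \cite{MNOP} conjectured that the series obtained by varying $\ch_3$ becomes rational after division by a power of the MacMahon function.
We call this quotient the \emph{reduced} series.
The conjecture is a theorem of Bridgeland and Toda \cite{Br1,To1}, and Toda \cite{To3} extended it to higher rank when rank and degree are coprime.
That hypothesis excludes, for instance, every class of rank at least two with $c_1=0$.

In this paper we treat all classes of positive rank.
The answer depends on the notion of stability, a distinction which is invisible in the coprime case.

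\begin{thm*}
For slope stability, the reduced DT series is rational in every class of positive rank.
For Gieseker stability, the same statement holds if and only if $e(X)=0$.
\end{thm*}

The proof is by wall-crossing in a motivic Hall algebra.
Two features do not occur in the coprime case.
\begin{enumerate}
\item \emph{Objects of positive rank interact.}
They can be extensions of one another, so the invariants come from a logarithm in the Hall algebra.
We therefore cross walls for all ranks of a given slope at once.
The wall-crossing is then a conjugation, which commutes with the logarithm.
\item \emph{The order of Harder--Narasimhan factors depends on $\ch_3$.}
Passing to a finer stability condition produces products of series, truncated by linear inequalities and weighted by Euler pairings.
This operation preserves rational functions.
It does not preserve rational multiples of powers of the MacMahon function.
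\end{enumerate}

\subsection{Statement of results}
Throughout, $X$ is a connected smooth projective threefold with $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$, and $H$ is an ample divisor.
We put
\[
M(q)=\prod_{k\ge1}(1-q^k)^{-k},\qquad M_r(q)=M\bigl((-1)^rq\bigr)^{r\,e(X)}.
\]
We write Chern characters as $v=(r,D,-\beta,-n)\in H^{2*}(X,\Q)$.
We call $\alpha=(r,D,\beta)$ the \emph{type} of $v$ and abbreviate $v=(\alpha,n)$.
For a fixed type, $n$ runs through a coset of $\Z$ in $\frac16\Z$.
Given invariants $J(v)$, set
\[
J_\alpha(q)=\sum_n J(\alpha,n)\,q^n .
\]
All our rational functions lie in the ring
\[
\cR=\Q\bigl[q^{\pm1/6},\,(1-q^k)^{-1} : k\ge1\bigr],
\]
which we embed in $\Q((q^{1/6}))$ by expanding at $q=0$.

\subsubsection{Slope stability}
For $r>0$, let $DT^\mu(v)\in\Q$ be the Joyce--Song invariant of slope semistable torsion free sheaves.
Let $PT^\mu(v)\in\Q$ be the analogous invariant of the complexes $E$ of \cite[Def.~3.1]{To3}.
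These have cohomology in degrees $0$ and $1$, with $\cH^0(E)$ torsion free and slope semistable, $\cH^1(E)$ zero-dimensional, and $\Hom(\cO_x[-1],E)=0$ for all $x\in X$.
We construct this invariant in Section~\ref{sec:slope}.

\begin{thmA}
For every type $\alpha=(r,D,\beta)$ with $r>0$ we have
\[
DT^\mu_\alpha=M_r\cdot PT^\mu_\alpha,\qquad PT^\mu_\alpha\in\cR .
\]
Moreover, $PT^\mu_{(r,D,\beta)}(q^{-1})=PT^\mu_{(r,-D,\beta)}(q)$ as rational functions.
\end{thmA}

\subsubsection{Finer stability conditions}
We consider three further invariants:
\begin{itemize}
\item $DT(v)$ counts Gieseker semistable sheaves;
\item $DT^{\tr}(v)$ counts torsion free sheaves that are semistable for the reduced Hilbert polynomial with its constant term omitted;
\item $PT(v)$ counts complexes that are semistable for Bayer's polynomial PT stability condition \cite{Bay,Lo}.
\end{itemize}
If $\gcd(r,DH^2)=1$, then $DT=DT^{\tr}=DT^\mu$ and $PT=PT^\mu$ are the invariants of \cite{To3}.

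The number $\frac12DH^2-\beta H$ is an integer by Riemann--Roch.
We call $\alpha$ \emph{primitive} if
\[
\gcd\bigl(r,\;DH^2,\;\tfrac12DH^2-\beta H\bigr)=1 .
\]
Gieseker semistable sheaves of primitive type are stable, so in this case $DT(v)$ is Thomas's original invariant.

\begin{thmB}
Let $\alpha$ be a type of rank $r>0$.
Then $PT_\alpha$ and $DT^{\tr}_\alpha/M_r$ lie in $\cR$.
If $e(X)=0$, or if $\alpha$ is primitive, then $DT_\alpha/M_r$ lies in $\cR$.
\end{thmB}

\subsubsection{Failure of rationality}
Some hypothesis is needed for Gieseker stability.

\begin{thmC}
Assume $e(X)\ne0$.
Let $\alpha$ be a type of rank $r>0$ such that either
\begin{enumerate}
\item $\alpha=(1,0,0)$, or
\item $b_2(X)=1$, the type $\alpha$ is primitive, and $DT_\alpha\neq0$.
\end{enumerate}
Then $DT_{2\alpha}/M_{2r}$ is transcendental over $\C(q)$.
\end{thmC}

These three theorems imply the one stated above.
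Both behaviours occur infinitely often on a single threefold.

\begin{corD}
On a smooth quintic threefold, consider Gieseker semistable sheaves of rank two with $c_1=0$ and fixed $c_2H\ge0$.
Their reduced DT series is rational if $c_2H$ is odd, and transcendental if $c_2H$ is even.
\end{corD}

We do not classify all non-primitive types whose reduced Gieseker series is rational, and we do not treat motivic refinements.

\subsection{Outline of proofs}
Let $\cC$ be the category of slope semistable sheaves of a fixed slope.
Let $\cT_\delta$ consist of the sheaves of dimension at most one whose Harder--Narasimhan (HN) slopes exceed $\delta$.
We define a category of complexes $\cP_\delta$ and prove the Hall algebra identity
\[
\log\one_{\cC}=\one_{\cT_\delta[-1]}*\log\one_{\cP_\delta}*\one_{\cT_\delta[-1]}^{-1}.
\]
For $\delta=\infty$ this compares $DT^\mu$ with $PT^\mu$.
For finite $\delta$, derived duality shows that $\cP_\delta$ has only finitely many Chern characters of each type.
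This gives Theorem~\ref{thm:slope}.

The Baker--Campbell--Hausdorff formula relates the finer invariants to the slope invariants.
Its terms are sums of quasi-polynomials over rational polyhedra, and Theorem~\ref{thm:fine} follows by induction on the rank.

In Theorem~\ref{thm:failure} there is only one correction term.
We write it as an integral over a circle.
After division by the MacMahon factor, it grows exponentially as $q$ tends to one of the points $\pm1$.

\subsection{Previous work}
The closest result is Toda's theorem for coprime rank and degree \cite[Thms.~1.2, 1.3]{To3}.
Our categories are variants of his, and the use of torsion pairs and duality goes back to \cite{To1,Br1}.
We use the formulation of these arguments by Beentjes, Calabrese and Rennemo \cite{BCR}.
The method of Section~\ref{sec:fine}, summing iterated brackets as quasi-polynomials over cones, is also theirs.
They used it for rank one stable pairs on orbifolds.

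Non-coprime invariants have been computed for D0--D6 states and for some local curves \cite[\S6.5]{KS}, \cite{To2,Na,CDP}.
In particular, \cite{To2} contains a rank two D0--D6 formula of the same kind as \eqref{eq:double}.

Feyzbakhsh and Thomas \cite{FT} express each higher rank invariant through rank one invariants, assuming a Bogomolov--Gieseker inequality; see \cite{LLPZ,Re} for the removal of this assumption.
Their formula depends on the individual class, whereas our results concern the series over all $\ch_3$.
Rationality for Euler characteristics of Quot schemes is studied in \cite{GK}, and the moduli spaces on the higher rank DT/PT wall in \cite{Lo,JLMM,PaTa}.

\subsection{Conventions}
The ground field is $\C$.
We write $\Coh_{\le i}$ for the category of coherent sheaves on $X$ of dimension at most $i$, and $\DD=R\cH om(-,\cO_X)$.
Tuples of real numbers are ordered lexicographically.
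The parameter $\delta$ is always an irrational real number or $\infty$.

\section{Preliminaries}

\subsection{Numerical classes}
Let $\Gamma$ be the image of $\ch\colon K(X)\to H^{2*}(X,\Q)$.
The Euler pairing on $\Gamma$ is
\begin{equation}\label{eq:euler}
\chi(v,v')=r'n-rn'+D\beta'-D'\beta+\tfrac1{12}c_2(X)(rD'-r'D).
\end{equation}

Fix $\mu\in\Q$.
Let $\cC=\cC_\mu$ consist of $0$ and the slope semistable torsion free sheaves with $DH^2/r=\mu$.
Define an additive function on $\Gamma$ by
\[
d(v)=\beta H+\frac{\mu^2}{2H^3}\,r .
\]
Its image is a discrete subgroup of $\Q$.
For $0\neq G\in\cC$, put $D_0=D-(r\mu/H^3)H$, so that $D_0H^2=0$.
The Bogomolov inequality $(D^2+2r\beta)H\ge0$ and the Hodge index theorem give
\begin{equation}\label{eq:bog}
2r\,d(G)\ \ge\ -D_0^2H\ \ge\ 0 .
\end{equation}
The form $-D_0^2H$ is positive definite on divisor classes with $D_0H^2=0$.
Hence bounding $r$ and $d$ leaves finitely many possibilities for $D$.

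If $T\in\Coh_{\le1}$ has curve class $\gamma$ and $\chi(T)=k$, then $T[-1]$ has Chern character
\[
w_{k,\gamma}=(0,0,-\gamma,-k),\qquad d(w_{k,\gamma})=H\gamma .
\]
Let $\Gamma^+_\mu$ be the monoid generated by the classes of objects of $\cC$ and of $\Coh_{\le1}[-1]$.
On $\Gamma^+_\mu$ we have $r,d\ge0$.
Its only classes with $r=d=0$ are the $w_{k,0}$ with $k\ge0$.

\begin{defn}
A subset of $\Gamma^+_\mu$ is \emph{admissible} if, for every $N$, it contains only finitely many classes with $r,d,n\le N$.
\end{defn}

On an admissible set, $n$ is bounded below once $r$ and $d$ are bounded.
It follows that if $S,S'$ are admissible, then so is $S+S'$, and the addition map $S\times S'\to S+S'$ has finite fibres.

\subsection{Boundedness}
The slope of a non-zero $T\in\Coh_{\le1}$ is $k/H\gamma$, which is $\infty$ if $\gamma=0$.
Let $\cM_s$ consist of $0$ and the semistable sheaves of slope $s\in\Q\cup\{\infty\}$.
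Let $\cT_\delta$ be the extension closure of the $\cM_s$ with $s\ge\delta$, and $\cF_\delta$ that of the $\cM_s$ with $s<\delta$.
Then $(\cT_\delta,\cF_\delta)$ is a torsion pair on $\Coh_{\le1}$, and $\cT_\infty=\Coh_{\le0}$.

\begin{lem}\label{lem:bounded}
For every $N$, the objects of $\cC$ and of $\cT_\delta[-1]$ with $r,d,n\le N$ form bounded families.
\end{lem}
\begin{proof}
We use the theorem of Maruyama and Langer \cite[Thm.~4.4]{La}.
Write the Hilbert polynomial for a very ample multiple of $H$ as $\sum_{i=0}^3a_i\binom{m+3-i}{3-i}$.
The theorem says that slope semistable torsion free sheaves with fixed $a_0,a_1$, and with $a_2,a_3$ bounded below, form a bounded family.

For $G\in\cC$, the rank determines $a_0$ and $a_1$, and $0\le d\le N$ bounds $a_2$ on both sides.
By \eqref{eq:bog}, the class $D$ lies in a finite set.
Thus $\chi(G)=-n+c_2(X)D/12$ is bounded below, and so is $a_3$.

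For $T\in\cT_\delta$ we may assume $\delta$ finite.
There are at most $N$ one-dimensional HN factors, and every HN factor has $\chi\ge-|\delta|N$.
As $\chi(T)\le N$, the factors have finitely many possible Hilbert polynomials.
Semistable sheaves with a given Hilbert polynomial are bounded \cite[Thm.~3.3.7]{HL}.
\end{proof}

\subsection{Rational functions}
A function on a lattice is a \emph{quasi-polynomial} if it is polynomial on each coset of some sublattice of finite index.
A series in $\Q((q^{1/6}))$ lies in $\cR$ exactly when its coefficients agree with a quasi-polynomial for all large exponents.

\begin{lem}\label{lem:reexpand}
Let $p\colon\Z\to\Q$ be a quasi-polynomial, let $c\notin\Z$ be real, and let $\Phi(q)=\sum_{k>c}p(k)q^k\in\cR$.
The rational function $\Phi(q^{-1})$ has expansion $-\sum_{k>-c}p(-k)q^k$ at $q=0$.
\end{lem}
\begin{proof}
The two-sided series $\sum_{k\in\Z}p(k)q^k$ is annihilated by some $(1-q^\ell)^m$.
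Hence the expansion of $\Phi$ at $q=\infty$ is $-\sum_{k<c}p(k)q^k$.
\end{proof}

The next lemma extends the summation over ordered cones used in \cite[\S2]{BCR}.

\begin{lem}\label{lem:cones}
Let $g_i=\sum_na_i(n)q^n\in\cR$ for $i=1,\dots,k$.
Let $P\colon(\frac16\Z)^k\to\Q$ be a quasi-polynomial.
Let $C\subset(\frac16\Z)^k$ be defined by finitely many affine linear equations and inequalities with rational coefficients.
Then
\[
\sum_{(n_1,\dots,n_k)\in C}P(n_1,\dots,n_k)\,a_1(n_1)\cdots a_k(n_k)\,q^{n_1+\dots+n_k}\ \in\ \cR .
\]
\end{lem}
\begin{proof}
Choose a sufficiently divisible integer $\ell>0$.
Cover the support of each $a_i$ by finitely many disjoint sets, each a point or a progression $c+\ell\N$.
We can arrange that $a_i$ is polynomial on each of them, and that $P$ is polynomial on each product.
Up to a power of $q$, each product then contributes a sum
\[
\sum_{m\in C'}p(m)\,q^{\ell(m_1+\dots+m_k)} .
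\]
Here $p$ is a polynomial, and $C'\subset\N^k$ is the set of lattice points of a rational polyhedron.
The polyhedron may be taken closed, since on a lattice strict inequalities can be replaced by weak ones.

By Gordan's lemma, the lattice points of the recession cone form a finitely generated monoid, over which $C'$ is a finitely generated module.
By the Hilbert--Serre theorem, $\sum_{m\in C'}y^m$ is a polynomial divided by a product of factors $1-y^b$ with $b\in\N^k\setminus\{0\}$.
Now apply the operator $p(y_1\partial_{y_1},\dots,y_k\partial_{y_k})$ and set every $y_i=q^\ell$.
\end{proof}

\section{Categories and duality}
In this section we introduce the categories that interpolate between PT complexes and their duals.

\subsection{The categories $\cB_\delta$ and $\cP_\delta$}
Let $\cA\subset D^b(X)$ consist of the complexes $E$ with cohomology in degrees $0$ and $1$, such that $\cH^1(E)\in\Coh_{\le1}$ and $\cH^0(E)$ has no non-zero subsheaf in $\Coh_{\le1}$.
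It is a shifted tilt of $\Coh(X)$, hence the heart of a bounded t-structure.
The long exact cohomology sequence shows that $\Coh_{\le1}[-1]\subset\cA$ is closed under subobjects, quotients and extensions.

\begin{defn}
Define full subcategories of $\cA$ by
\begin{align*}
\cB_\delta&=\{E\in\cA\mid \cH^0(E)\in\cC,\ \cH^1(E)\in\cT_\delta\},\\
\cP_\delta&=\{E\in\cB_\delta\mid \Hom(\cT_\delta[-1],E)=0\}.
\end{align*}
We write $\cP_{\mu,\delta}$ when the slope needs to be specified.
\end{defn}

Non-zero objects of $\cP_\delta$ have positive rank.
The category $\cP_\infty$ consists of the complexes of slope $\mu$ counted by $PT^\mu$.

\begin{lem}\label{lem:decomp}
The categories $\cB_\delta$ and $\cP_\delta$ are closed under extensions.
Every $E\in\cB_\delta$ fits into unique exact sequences in $\cA$
\[
0\to G\to E\to T'[-1]\to0,\qquad 0\to T[-1]\to E\to P\to0,
\]
with $G\in\cC$, $T,T'\in\cT_\delta$ and $P\in\cP_\delta$.
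\end{lem}
\begin{proof}
A torsion free sheaf which agrees with an object of $\cC$ outside codimension two lies in $\cC$.
Closure under extensions therefore follows from the long exact cohomology sequence.
The first exact sequence is given by truncation.

For the second, let $T[-1]\subset E$ be any subobject with $T\in\cT_\delta$, and let $P$ be the quotient.
There is an exact sequence
\[
0\to\cH^0(E)\to\cH^0(P)\to T\to\cH^1(E)\to\cH^1(P)\to0 .
\]
The torsion subsheaf of $\cH^0(P)$ embeds in $T$, so it vanishes because $P\in\cA$.
Hence $\cH^0(E)\subset\cH^0(P)\subset\cH^0(E)^{\vee\vee}$, and $P\in\cB_\delta$.

Along an increasing chain of such subobjects, the sheaves $\cH^0(P)$ increase inside $\cH^0(E)^{\vee\vee}$.
The images of $T$ increase inside $\cH^1(E)$.
Both chains stabilise, so the original one does too.
Choose $T$ maximal.
As $\cT_\delta[-1]$ is closed under quotients and extensions, we have $\Hom(\cT_\delta[-1],P)=0$.
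In both sequences, uniqueness follows from the vanishing of morphisms from the left-hand category to the right-hand one.
\end{proof}

\subsection{Duality}
The functor $\DD$ acts on classes by $(r,D,\beta,n)\mapsto(r,-D,\beta,-n)$.
It changes the sign of $\mu$ and preserves $d$.

For a pure one-dimensional sheaf $F$ we have $\DD(F[-1])=F^*[-1]$, where $F^*=\lExt^2(F,\cO_X)$.
The functor $F\mapsto F^*$ exchanges $\cM_s$ and $\cM_{-s}$.
For finite $\delta$, it therefore exchanges $\cF_{\delta}$ with the pure one-dimensional sheaves in $\cT_{-\delta}$.
This uses the irrationality of $\delta$.

\begin{lem}\label{lem:dual}
For finite $\delta$ we have $\DD(\cP_{\mu,\delta})=\cP_{-\mu,-\delta}$.
\end{lem}
\begin{proof}
Let $E\in\cP_{\mu,\delta}$, with $G=\cH^0(E)$ and $T=\cH^1(E)$.
Since $G$ is torsion free, $\lExt^i(G,\cO_X)$ has codimension at least $i+1$ for $i\ge1$.
The triangle $\DD(T)[1]\to\DD E\to\DD G$ shows that $\DD E$ has cohomology in degrees $0,1,2$, that $\cH^1(\DD E)\in\Coh_{\le1}$, and that
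\[
\cH^0(\DD E)=\ker\bigl(G^\vee\to\lExt^2(T,\cO_X)\bigr)\in\cC_{-\mu}.
\]
For every $x\in X$ we have
\[
\Hom(\cH^2(\DD E),\cO_x)=\Hom(\DD E,\cO_x[-2])=\Hom(\cO_x[-1],E)=0 ,
\]
so $\cH^2(\DD E)=0$.
For $F\in\cF_{-\delta}$ we then get
\[
\Hom(\cH^1(\DD E),F)=\Hom(F^*[-1],E)=0 ,
\]
so $\cH^1(\DD E)\in\cT_{-\delta}$.

Finally, $\Hom(\cO_x[-1],\DD E)=\Hom(E,\cO_x[-2])=0$ for degree reasons.
For a pure one-dimensional $F\in\cT_{-\delta}$, we have $\Hom(F[-1],\DD E)=\Hom(T,F^*)=0$.
Thus $\DD E\in\cP_{-\mu,-\delta}$.
Equality follows because $\DD$ is an involution.
\end{proof}

\begin{prop}\label{prop:finite}
The classes of objects of $\cB_\delta$ form an admissible set.
If $\delta$ is finite, then for every $N$:
\begin{enumerate}
\item the objects of $\cP_\delta$ with $r,d\le N$ have finitely many Chern characters;
\item the objects of $\cB_\delta$ with $r,d\le N$ have finitely many types.
\end{enumerate}
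In particular, \textup{(2)} holds for the subcategories $\cC$ and $\cP_\infty$.
\end{prop}
\begin{proof}
Admissibility follows from Lemma~\ref{lem:bounded} and the first sequence of Lemma~\ref{lem:decomp}.
It gives (1) for the classes with $n\le0$, and Lemma~\ref{lem:dual} then gives (1) for those with $n\ge0$.
Part (2) follows from (1) and the second sequence of Lemma~\ref{lem:decomp}, since there are finitely many effective curve classes of bounded degree.
\end{proof}

\section{Hall algebras}
In this section we state the results on motivic Hall algebras that we use, and fix a completion.

\subsection{The integration map}
The objects of $\cA$ form an open substack $\mathfrak A=\coprod_v\mathfrak A_v$ of Lieblich's stack of complexes \cite{Lie}.
The stack of short exact sequences is of finite type over $\mathfrak A\times\mathfrak A$; see \cite[\S4, App.~B]{BCR} for both facts.
Let $H(\cA)=K(\mathrm{St}/\mathfrak A)$ be the motivic Hall algebra with rational coefficients \cite{Br2}.
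In a product $a*b$, the first factor is the subobject.

Let $\Lambda$ be the Grothendieck $\Q$-algebra of varieties, with $\LL=[\mathbf A^1]$ and all $[\mathbf P^k]$ inverted.
Let $\mathfrak h\subset H(\cA)$ be the $\Lambda$-span of the elements $(\LL-1)^{-1}[Y\to\mathfrak A]$, where $Y$ is a variety.
Let $\mathfrak g=\bigoplus_{v\in\Gamma}\Q\,x^v$, with Lie bracket
\begin{equation}\label{eq:bracket}
[x^v,x^w]=(-1)^{\chi(v,w)-1}\chi(v,w)\,x^{v+w}.
\end{equation}

\begin{thm}[{\cite[Thms.~5.1, 5.2]{Br2}, \cite[Thms.~2.6, 2.8]{To3}}]\label{thm:integration}
The subspace $\mathfrak h$ is closed under commutators.
There is a homomorphism of Lie algebras $\Psi\colon\mathfrak h\to\mathfrak g$ with
\[
\Psi\bigl(\lambda\,(\LL-1)^{-1}[Y\xrightarrow{f}\mathfrak A_v]\bigr)=-e(\lambda)\,e(Y,f^*\nu)\,x^v\qquad(\lambda\in\Lambda),
\]
where $e(Y,f^*\nu)$ is the Euler characteristic weighted by the Behrend function $\nu$ of $\mathfrak A$.
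\end{thm}

\subsection{Completion}
From now on we replace $H(\cA)$, $\mathfrak h$ and $\mathfrak g$ by the spaces of formal sums $\sum_va_v$ with admissible support in $\Gamma_\mu^+$.
Products, brackets and $\Psi$ extend to these spaces.

Power series in an element without constant term also converge.
Indeed, in a product of total class satisfying $r,d\le N$, only boundedly many factors have $(r,d)\neq(0,0)$.
Every other factor increases $n$ by at least one.

A subcategory $\cE\subset\cA$ \emph{defines an element} $\one_\cE$ if its classes form an admissible set, and its objects of each class form a constructible subset of finite type in $\mathfrak A$.
If $\log\one_\cE\in\mathfrak h$, we call the coefficients of $\Psi(\log\one_\cE)$ the \emph{invariants of} $\cE$.
The categories $\cC$, $\cM_s[-1]$ and $\cT_\delta[-1]$ are open, so they define elements by Lemma~\ref{lem:bounded}.

\begin{thm}[Joyce {\cite[Thm.~8.7]{Joy}}; see {\cite[\S6]{Br1}}]\label{thm:nopoles}
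The elements $\log\one_\cC$ and $\log\one_{\cM_s[-1]}$ lie in $\mathfrak h$.
\end{thm}

Joyce's theorem is stated for $\Coh(X)$.
It applies here because $\cC$ and $\cM_s$ have the same moduli stacks and exact sequences in $\Coh(X)$ as their images have in $\cA$.
The resulting invariants are those of Joyce and Song \cite{JS}.
We denote them by $DT^\mu(v)$ for $\cC$, and by $N_{k,\gamma}$ in class $w_{k,\gamma}$.
By \cite[\S6.3]{JS},
\begin{equation}\label{eq:points}
N_{k,0}=-e(X)\sum_{j\mid k}j^{-2}\qquad(k>0).
\end{equation}

\begin{lem}\label{lem:transport}
Let $\cE,\cE'\subset\cA$ be extension-closed subcategories whose invariants are defined, possibly for different values of $\mu$.
Let $\Theta$ be $\DD$ or $-\otimes\cO_X(H)$, and suppose $\Theta(\cE)=\cE'$.
Then the invariant of $\cE$ in class $v$ equals that of $\cE'$ in class $\Theta(v)$.
\end{lem}
\begin{proof}
The functor $\Theta$ induces an automorphism of the stack of complexes, and it preserves or reverses exact triangles.
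It thus takes each power of $\one_\cE-1$ to the same power of $\one_{\cE'}-1$.
Write a component of $(\LL-1)\log\one_\cE$ as a $\Lambda$-linear combination of varieties over $\mathfrak A$.
By restriction, we may assume that they map to the locus of $\cE$.
Composing with $\Theta$ gives such an expression for $\cE'$, with the same Behrend weights.
\end{proof}

In particular, we recover the well-known relations
\begin{equation}\label{eq:Nsym}
N_{k,\gamma}=N_{k+H\gamma,\gamma}=N_{-k,\gamma}\qquad(\gamma\ne0).
\end{equation}

\section{Rationality for slope stability}\label{sec:slope}
In this section we define the invariants of $\cP_\delta$ and prove Theorem~\ref{thm:slope}.

\subsection{The wall-crossing formula}
Put $\epsilon_\delta=\log\one_{\cT_\delta[-1]}$.

\begin{prop}\label{prop:wallcrossing}
The category $\cP_\delta$ defines an element.
Both $\epsilon_\delta$ and $\log\one_{\cP_\delta}$ lie in $\mathfrak h$, and
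\begin{equation}\label{eq:wallcrossing}
\Psi(\log\one_\cC)=\exp\bigl(\ad\Psi(\epsilon_\delta)\bigr)\,\Psi(\log\one_{\cP_\delta}).
\end{equation}
Moreover, $\Psi(\epsilon_\delta)=\sum N_{k,\gamma}\,x^{w_{k,\gamma}}$, where the sum is over the classes of slope at least $\delta$.
\end{prop}
\begin{proof}
In each class, the locus of $\cB_\delta$ is the image of a finite type stack of extensions, by Lemmas~\ref{lem:bounded} and~\ref{lem:decomp}.
So it is constructible and of finite type.
An object of $\cB_\delta$ lies outside $\cP_\delta$ exactly when it has a non-zero subobject in $\cT_\delta[-1]$, and the quotient is then in $\cB_\delta$.
By admissibility, such objects again form the image of a finite type stack.
Thus $\cB_\delta$ and $\cP_\delta$ define elements.

The existence and uniqueness in Lemma~\ref{lem:decomp} give
\[
\one_\cC*\one_{\cT_\delta[-1]}=\one_{\cB_\delta}=\one_{\cT_\delta[-1]}*\one_{\cP_\delta}.
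\]
Conjugation commutes with the logarithm, so
\[
\log\one_{\cP_\delta}=\exp(-\ad\epsilon_\delta)\log\one_\cC .
\]

By HN filtrations, $\one_{\cT_\delta[-1]}$ is the product of the $\one_{\cM_s[-1]}$ for $s\ge\delta$, in decreasing order of $s$.
The Baker--Campbell--Hausdorff formula and Theorem~\ref{thm:nopoles} show that $\epsilon_\delta\in\mathfrak h$.
The Euler pairing vanishes on the classes $w_{k,\gamma}$, so $\Psi$ kills all brackets in that formula.
This computes $\Psi(\epsilon_\delta)$.
The remaining claims follow from Theorems~\ref{thm:integration} and~\ref{thm:nopoles}.
\end{proof}

\begin{defn}
Let $PT^\mu(v)$ be the invariants of $\cP_\infty$.
For finite $\delta$, let $L^\delta(v)$ be the invariants of $\cP_\delta$.
In both cases $\mu$ is taken to be the slope of $v$.
\end{defn}

By Proposition~\ref{prop:finite}, each $L^\delta_\alpha$ is a Laurent polynomial in $q^{1/6}$.
Lemmas~\ref{lem:dual} and~\ref{lem:transport} give
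\begin{equation}\label{eq:Lsym}
L^{\delta}_{(r,D,\beta)}(q^{-1})=L^{-\delta}_{(r,-D,\beta)}(q).
\end{equation}

\subsection{Rationality and symmetry}

\begin{thm}\label{thm:slope}
For every type $\alpha=(r,D,\beta)$ with $r>0$ we have
\[
DT^\mu_\alpha=M_r\cdot PT^\mu_\alpha,\qquad PT^\mu_\alpha\in\cR .
\]
Moreover, $PT^\mu_{(r,D,\beta)}(q^{-1})=PT^\mu_{(r,-D,\beta)}(q)$ as rational functions.
\end{thm}
\begin{proof}
Fix $r$ and $D$, and write $x^v$ as $t^\beta q^n$.
By \eqref{eq:euler} and \eqref{eq:bracket}, the operator $\ad x^{w_{k,\gamma}}$ is multiplication by
\[
(-1)^{rk-D\gamma-1}(rk-D\gamma)\,t^\gamma q^k .
\]
We have $\log M(q)=\sum_{k\ge1}c_kq^k$ with $c_k=k\sum_{j\mid k}j^{-2}$.
So \eqref{eq:points} shows that the Lie algebra automorphism
\begin{equation}\label{eq:Xi}
\Xi=\exp\bigl(\ad\Psi(\epsilon_\infty)\bigr)
\end{equation}
acts in rank $r$ as multiplication by $M_r$.
The first claim is now \eqref{eq:wallcrossing} for $\delta=\infty$.

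For finite $\delta$ and an effective curve class $\gamma\neq0$, set
\[
\Phi^\delta_{r,D,\gamma}(q)=\sum_{k>\delta H\gamma}(-1)^{rk-D\gamma-1}(rk-D\gamma)\,N_{k,\gamma}\,q^k .
\]
Dividing \eqref{eq:wallcrossing} by $M_r$ gives
\begin{equation}\label{eq:product}
\sum_\beta PT^\mu_{(r,D,\beta)}\,t^\beta=\exp\Bigl(\sum_{\gamma\ne0}\Phi^\delta_{r,D,\gamma}\,t^\gamma\Bigr)\sum_\beta L^\delta_{(r,D,\beta)}\,t^\beta .
\end{equation}
The series $L^\delta_\alpha$ vanishes when $d<0$, so each coefficient of $t^\beta$ on the right is a finite sum.
By \eqref{eq:Nsym}, the coefficients of $\Phi^\delta_{r,D,\gamma}$ are given by a quasi-polynomial in $k$.
Hence $\Phi^\delta_{r,D,\gamma}\in\cR$, and therefore $PT^\mu_\alpha\in\cR$.

Finally, Lemma~\ref{lem:reexpand} and \eqref{eq:Nsym} give
\[
\Phi^\delta_{r,D,\gamma}(q^{-1})=\Phi^{-\delta}_{r,-D,\gamma}(q).
\]
Together with \eqref{eq:Lsym}, this shows that $q\mapsto q^{-1}$ takes the right side of \eqref{eq:product} for $(r,D,\delta)$ to the right side for $(r,-D,-\delta)$.
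\end{proof}

\section{Finer stability conditions}\label{sec:fine}
In this section we compare the invariants $DT$, $DT^{\tr}$ and $PT$ with the slope invariants, and prove Theorem~\ref{thm:fine}.

\subsection{Harder--Narasimhan filtrations}
On classes of positive rank and slope $\mu$, define
\[
\phi_{DT}=\Bigl(-\frac{\beta H}r,\ \frac{c_2(X)D/12-n}{r}\Bigr),\qquad
\phi_{\tr}=-\frac{\beta H}r,\qquad
\phi_{PT}=\Bigl(-\frac{\beta H}r,\ \frac nr\Bigr).
\]
The function $\phi_{DT}$ orders these classes in the same way as the reduced Hilbert polynomial.
The Gieseker HN factors of an object of $\cC$ lie in $\cC$.
Merging the factors with equal $\phi_{\tr}$ gives the HN filtration for the truncated polynomial.

For PT stability, choose $z_0,\dots,z_3$ in the upper half plane with
\[
\arg z_2>\arg z_0>\arg z_3>\arg z_1 .
\]
Order the non-zero objects of $\cA$ by the argument, for $m\gg0$, of
\[
z_3\,rH^3m^3+z_2\,DH^2m^2+z_1\,\beta H\,m+z_0\,n .
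\]
Up to the shift $[1]$, this is Bayer's PT stability condition, and it has HN filtrations in $\cA$ \cite[Thm.~3.2.2, \S6]{Bay}.

Objects of positive rank have limiting phase $\arg z_3$, and they are ordered by the pair $(DH^2/r,\phi_{PT})$.
An object of rank zero with $i$-dimensional support has limiting phase $\arg z_i$.
The first half of the next lemma is due to Lo \cite{Lo}.

\begin{lem}\label{lem:HN}
A PT-semistable object of positive rank and slope $\mu$ lies in $\cP_\infty$.
The HN factors of any object of $\cP_\infty$ lie in $\cP_\infty$.
\end{lem}
\begin{proof}
Let $E$ be semistable of positive rank.
Each of the following would destabilise it:
\begin{itemize}
\item a non-zero torsion part of $\cH^0(E)$;
\item a saturated subsheaf of $\cH^0(E)$ of slope greater than $\mu$;
\item a subobject $\cO_x[-1]$;
\item the quotient $\cH^1(E)[-1]$, if it were one-dimensional.
\end{itemize}
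As $\cO_x[-1]$ is simple in $\cA$, this proves the first claim.

Now let $0\ne E\in\cP_\infty$, with first HN factor $A$ and last HN factor $B$.
We have $\cH^0(A)\subset\cH^0(E)$.
If $A$ had rank zero, it would lie in $\Coh_{\le1}[-1]$.
Its phase is at least that of $E$, so it would be zero-dimensional, contradicting $E\in\cP_\infty$.
Thus $A$ has positive rank and slope at most $\mu$.

If $B$ had rank zero, it would be one-dimensional, since its phase is at most that of $E$.
This is impossible because $\cH^1(B)$ is a quotient of $\cH^1(E)$.

All factors therefore have limiting phase $\arg z_3$, and hence positive rank.
Their slopes are at most $\mu$ and have weighted average $\mu$, so they all equal $\mu$.
The first claim now applies to each factor.
\end{proof}

\subsection{The comparison formula}
Let $(\cE,\phi)$ be one of $(\cC,\phi_{DT})$, $(\cC,\phi_{\tr})$ and $(\cP_\infty,\phi_{PT})$.
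Let $\cE_s\subset\cE$ consist of $0$ and the semistable objects with $\phi=s$.

An object of $\cE$ is unstable exactly when it has a subobject $A$ and quotient $B$, both non-zero and in $\cE$, with $\phi(A)>\phi(B)$.
As in Proposition~\ref{prop:wallcrossing}, this is a constructible condition.
So $\cE_s$ defines an element, and HN filtrations give
\begin{equation}\label{eq:HN}
\one_\cE=\prod_{s\text{ decreasing}}\one_{\cE_s}.
\end{equation}
Let $J$ denote the invariants of $\cE$, so $J$ is $DT^\mu$ or $PT^\mu$.

\begin{prop}\label{prop:BCH}
Each $\log\one_{\cE_s}$ lies in $\mathfrak h$.
The resulting invariants $J^\phi$ satisfy
\begin{equation}\label{eq:BCH}
\begin{split}
J(v)\,x^v={}&J^\phi(v)\,x^v\\
&+\sum_{k\ge2}\ \sum_{v_1+\dots+v_k=v}c(v_1,\dots,v_k)\prod_{i=1}^kJ^\phi(v_i)\;
[\cdots[x^{v_1},x^{v_2}],\dots,x^{v_k}] .
\end{split}
\end{equation}
The sum is finite, and the $v_i$ run over classes of non-zero objects of $\cE$.
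The coefficient $c(v_1,\dots,v_k)\in\Q$ depends only on $k$ and on which of $<,=,>$ holds between $\phi(v_i)$ and $\phi(v_j)$ for each $i,j$.
\end{prop}
\begin{proof}
Consider the series $\log\prod_s\exp(y_s)$ in non-commuting variables indexed by a totally ordered set.
The coefficient of a word $y_{s_1}\cdots y_{s_k}$ depends only on the order relations among the $s_i$.
This series is a Lie series.
By the Dynkin--Specht--Wever theorem, it is unchanged if each word is replaced by $\frac1k[\cdots[y_{s_1},y_{s_2}],\dots,y_{s_k}]$.

Substitute $y_s=\log\one_{\cE_s}$ and use \eqref{eq:HN}.
In class $v$, admissibility leaves finitely many terms, and those with $k\ge2$ involve only classes of smaller rank.
Since $\log\one_\cE\in\mathfrak h$, induction on the rank shows that every component of $\log\one_{\cE_s}$ lies in $\mathfrak h$.
Applying $\Psi$ gives \eqref{eq:BCH}.
\end{proof}

In the three cases, $J^\phi$ is by definition $DT$, $DT^{\tr}$ and $PT$.
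The first of these is the Joyce--Song invariant for Gieseker stability.

Proposition~\ref{prop:BCH} also applies, with the same proof, when $\cE$ is the category of $\phi_{\tr}$-semistable sheaves with a fixed value of $\phi_{\tr}$, and $\phi=\phi_{DT}$.
In that case $J=DT^{\tr}$ and $J^\phi=DT$.

\subsection{Rationality}

\begin{thm}\label{thm:fine}
Let $\alpha$ be a type of rank $r>0$.
Then $PT_\alpha$ and $DT^{\tr}_\alpha/M_r$ lie in $\cR$.
If $e(X)=0$, or if $\alpha$ is primitive, then $DT_\alpha/M_r$ lies in $\cR$.
\end{thm}
\begin{proof}
We first show that if $J$ and $J^\phi$ are related by \eqref{eq:BCH} and all $J_\alpha$ lie in $\cR$, then all $J^\phi_\alpha$ lie in $\cR$.
We use induction on the rank.

Multiply the coefficient of $x^v$ in \eqref{eq:BCH} by $q^n$, and sum over all $v=(\alpha,n)$.
Group the terms according to the types $\alpha_1,\dots,\alpha_k$ of the $v_i=(\alpha_i,n_i)$ and the order relations among the $\phi(v_i)$.
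By Proposition~\ref{prop:finite}(2), there are finitely many groups.
Within one group:
\begin{itemize}
\item the coefficient $c$ is constant;
\item the order relations are rational affine linear conditions on $(n_1,\dots,n_k)$;
\item the bracket contributes $\prod_{j=2}^k(-1)^{\chi_j-1}\chi_j$, where $\chi_j=\chi(v_1+\dots+v_{j-1},v_j)$.
\end{itemize}
By \eqref{eq:euler}, each $\chi_j$ is an affine linear function of the $n_i$.
So the last product, extended by zero where some $v_i\notin\Gamma$, is a quasi-polynomial.
Each $J^\phi_{\alpha_i}$ lies in $\cR$ by induction.
By Lemma~\ref{lem:cones}, every group sums to an element of $\cR$, and thus $J^\phi_\alpha\in\cR$.

Combined with Theorem~\ref{thm:slope}, this proves $PT_\alpha\in\cR$.
If $e(X)=0$, then $M_r=1$ and $DT^\mu_\alpha\in\cR$, so it also proves $DT_\alpha\in\cR$.

Next let $\phi=\phi_{\tr}$.
Now $c$ depends only on the types of the $v_i$.
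Summing \eqref{eq:BCH} over $n$ therefore expresses $\sum_nDT^\mu(\alpha,n)x^{(\alpha,n)}$ as a Lie polynomial in the elements $\sum_nDT^{\tr}(\alpha_i,n)x^{(\alpha_i,n)}$.
Apply the automorphism $\Xi^{-1}$ of \eqref{eq:Xi}, which preserves types.
We find that the coefficients of the series $PT^\mu_\alpha$ and $DT^{\tr}_\alpha/M_r$ are again related by \eqref{eq:BCH}.
Hence $DT^{\tr}_\alpha/M_r\in\cR$.

Finally, compare $DT^{\tr}$ with $DT$ using \eqref{eq:BCH}.
All the $v_i$ have the same slope and the same $\phi_{\tr}$ as $v$.
So their integer vectors $(r,DH^2,\frac12DH^2-\beta H)$ are positive multiples of that of $v$.
If $\alpha$ is primitive, there are no terms with $k\ge2$, and $DT_\alpha=DT^{\tr}_\alpha$.
\end{proof}

\section{Failure of rationality for Gieseker stability}
In this section we prove Theorem~\ref{thm:failure} and apply it to the quintic.

\subsection{A transcendental series}
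For a Laurent series $G=\sum_{i\in\Z}b_iq^i$, put
\[
S(G)=\sum_{i,j}|i-j|\,b_ib_j\,q^{i+j}.
\]

\begin{lem}\label{lem:transcendental}
Let $G=M(q)^af(q)$, where $a$ is a non-zero integer and $0\ne f\in\cR\cap\Q(q)$.
Then $S(G)/M(q)^{2a}$ is transcendental over $\C(q)$.
\end{lem}
\begin{proof}
The series $G$ and $S(G)$ converge absolutely for $0<|q|<1$.
Put $q=-\operatorname{sgn}(a)\rho$, with $\rho=1-\eta$ and $\eta>0$ small.
An algebraic function grows at most like a power of $1/\eta$ as $\eta\to0$.
So it suffices to show that $|S(G)/G^2|$ grows faster than every such power.

For small $\eta$, the function $G$ has no zeros on the circle of radius $\rho$.
Define
\[
u(\theta)=\log\bigl|G(qe^{i\theta})/G(q)\bigr|^2 .
\]
This function is smooth, even and $2\pi$-periodic.
Thus $u(0)=u'(0)=u'(\pi)=0$.
Since $q$ and the $b_i$ are real, Fej\'er's integral
\[
|k|=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos k\theta}{1-\cos\theta}\,d\theta\qquad(k\in\Z)
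\]
gives
\begin{equation}\label{eq:fejer}
-\frac{S(G)}{G^2}=\frac1{2\pi}\int_{-\pi}^\pi\frac{\exp(u)-1-u}{1-\cos\theta}\,d\theta+\frac1{2\pi}\int_{-\pi}^\pi\frac{u}{1-\cos\theta}\,d\theta .
\end{equation}

Recall that $\log M(q)=\sum c_kq^k$, where $1\le c_k\le2k$.
We have
\[
u(\theta)=2a\sum_{k\ge1}c_kq^k(\cos k\theta-1)+\log\bigl|f(qe^{i\theta})/f(q)\bigr|^2 .
\]
For small $\eta$, all zeros and poles of $f$ are at distance at least $\eta$ from the circle.
So the last term is $O(\log(1/\eta))$, and its second derivative is $O(\eta^{-2})$.
Hence $|u''|\le K$, where $K$ is a constant multiple of $\eta^{-4}$.
It follows that $|u(\theta)|\le K\theta^2/2$, and the second term of \eqref{eq:fejer} has absolute value at most $3K$.

By our choice of the sign of $q$,
\[
u(\pi)=4|a|\sum_{k\text{ odd}}c_k\rho^k+O(\log(1/\eta))\ \ge\ \frac{4\rho}{1-\rho^2}-O(\log(1/\eta)).
\]
On the interval $[\pi-K^{-1/2},\pi]$ we therefore have $u\ge u(\pi)-\frac12\ge1/\eta$ for small $\eta$.
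There the first integrand of \eqref{eq:fejer} is at least $\frac14\exp(1/\eta)$, and it is non-negative everywhere.
We conclude that
\[
-\frac{S(G)}{G^2}\ \ge\ \frac{\exp(1/\eta)}{8\pi\sqrt K}-3K ,
\]
which grows faster than every power of $1/\eta$.
\end{proof}

\subsection{Types divisible by two}

\begin{thm}\label{thm:failure}
Assume $e(X)\ne0$.
Let $\alpha$ be a type of rank $r>0$ such that either
\begin{enumerate}
\item $\alpha=(1,0,0)$, or
\item $b_2(X)=1$, the type $\alpha$ is primitive, and $DT_\alpha\neq0$.
\end{enumerate}
Then $DT_{2\alpha}/M_{2r}$ is transcendental over $\C(q)$.
\end{thm}
\begin{proof}
We compare $DT^{\tr}_{2\alpha}$ with $DT_{2\alpha}$ using \eqref{eq:BCH}.
In both cases $\alpha$ is primitive.
So only $k=2$ occurs, and both $v_i$ have the same $r$, $DH^2$ and $\beta H$ as $\alpha$.

We claim that both $v_i$ have type $\alpha$.
This is clear if $b_2(X)=1$.
In case (1), a sheaf of class $v_i$ is $L\otimes I_Z$, with $L$ a line bundle and $\dim Z\le1$.
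It has slope $0$ and $d=0$.
By \eqref{eq:bog}, the class $c_1(L)$ is torsion, and then $d=0$ forces $Z$ to be finite.
This proves the claim.
In this case we also have $DT_\alpha\ne0$: its constant term counts the line bundles with torsion $c_1$, all of which are rigid.

Fix $n_0$ with $(\alpha,n_0)\in\Gamma$, and set
\[
G=\sum_{i\in\Z}b_iq^i,\qquad b_i=(-1)^{ri}DT(\alpha,n_0+i).
\]
By Theorem~\ref{thm:fine}, $G=M(q)^{re(X)}f(q)$ with $0\ne f\in\cR\cap\Q(q)$.

Let $v_1=(\alpha,n_0+i)$ and $v_2=(\alpha,n_0+j)$.
Then $\chi(v_1,v_2)=r(i-j)$, and $\phi_{DT}(v_1)>\phi_{DT}(v_2)$ exactly when $i<j$.
The quadratic term of $\log(\exp y_1\exp y_2)$ is $\frac12[y_1,y_2]$.
By \eqref{eq:bracket}, each pair $i<j$ thus contributes $\frac r2(j-i)b_ib_j$.
Summing gives
\begin{equation}\label{eq:double}
DT_{2\alpha}=DT^{\tr}_{2\alpha}-\frac r4\,q^{2n_0}S(G).
\end{equation}
Divide by $M_{2r}=M(q)^{2re(X)}$.
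The first term on the right becomes an element of $\cR$ by Theorem~\ref{thm:fine}.
The second becomes transcendental by Lemma~\ref{lem:transcendental}.
\end{proof}

\subsection{The quintic}

\begin{cor}\label{cor:quintic}
On a smooth quintic threefold with hyperplane class $H$, consider Gieseker semistable sheaves of rank two with $c_1=0$ and fixed $c_2H\ge0$.
Their reduced DT series is rational if $c_2H$ is odd, and transcendental if $c_2H$ is even.
\end{cor}
\begin{proof}
The type is $(2,0,c_2)$.
It is primitive if $c_2H$ is odd, and then Theorem~\ref{thm:fine} applies.

Let $\ell$ be the class of a line, and suppose $c_2=2m\ell$.
We have $b_2(X)=1$ and $e(X)=-200$.
By Theorem~\ref{thm:failure}, it suffices to show that $DT_{(1,0,m\ell)}=M_1\cdot PT^\mu_{(1,0,m\ell)}$ is non-zero.

We use \eqref{eq:product}.
Each $\Phi^\delta_{1,0,j\ell}$ has at most a double pole at $q=-1$.
For $j=1$ the pole is exactly double, since $N_{k,\ell}=2875$ is the virtual number of lines for every $k$.
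Moreover, $L^\delta_{(1,0,j\ell)}$ is a Laurent polynomial, equal to $0$ for $j<0$ and to $PT^\mu_{(1,0,0)}=1$ for $j=0$.
In the coefficient of $t^{m\ell}$, the term $(\Phi^\delta_{1,0,\ell})^m/m!$ therefore has pole order $2m$ at $q=-1$, and every other term has smaller pole order.
Hence $PT^\mu_{(1,0,m\ell)}\ne0$.
\end{proof}

\end{document}
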